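\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bo}{{\boldsymbol{\omega}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimH}{\dim_{\rm H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Wr}{Wr}

\begin{document}

\title[Laurent's exponents on the Veronese curve]{Joint spectrum and level sets of Laurent's exponents on the Veronese curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega_d(\xi)$ be the exponent of approximation to $(1,\xi,\dots,\xi^n)$ by rational subspaces of dimension $d+1$. For $\bo=(\omega_0,\dots,\omega_{n-1})$ put
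$$E_\bo=\{\xi\in\R:\ \omega_d(\xi)=\omega_d\ \text{ for } 0\le d\le n-1\}.$$
We prove that $E_\bo$ is nonempty exactly when $\bo$ satisfies the inequalities of Schmidt and Laurent. Thus the Veronese curve has the same joint spectrum as the whole space. We also prove that $\{\xi:\omega_d(\xi)=\omega\}$ and $\{\xi:\omega_d(\xi)\ge\omega\}$ have the same Hausdorff dimension for every possible value $\omega$, and we compute it for $\omega>d+1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ be an integer, let $\xi$ be a real number and let $\bu=(1,\xi,\dots,\xi^n)$ be the corresponding point of the Veronese curve. The height $H(V)$ of a rational subspace $V\subset\R^{n+1}$ is the covolume of $V\cap\Z^{n+1}$ in $V$, and $\dist(\bu,V)$ is the sine of the angle between $\bu$ and $V$. For $0\le d\le n-1$, define $\omega_d(\xi)$ as the supremum of the numbers $\omega$ such that
$$H(V)\le B,\qquad H(V)\dist(\bu,V)\le B^{-\omega}$$
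has a solution $V$ of dimension $d+1$ for arbitrarily large $B$. Asking for a solution for all large $B$ gives the uniform exponent $\widehat\omega_d(\xi)$. For transcendental $\xi$ the two extreme cases are classical. The exponent $\omega_0(\xi)$ is the exponent $\lambda_n(\xi)$ of simultaneous rational approximation to $\xi,\dots,\xi^n$. The exponent $\omega_{n-1}(\xi)$ is Mahler's $w_n(\xi)$, the supremum of the $w$ such that $|Q(\xi)|\le\|Q\|^{-w}$ for infinitely many integer polynomials $Q$ of degree at most $n$. Here $\|Q\|$ is the Euclidean norm of the coefficients.

The same definitions apply to any nonzero $\bu\in\R^{n+1}$. They are due to Laurent \cite{La}, who deduced from the work of Schmidt \cite{S67} that the exponents always satisfy
\begin{equation}\label{SL}
\omega_0\ge\frac1n,\qquad
\frac{d\,\omega_d}{\omega_d+d+1}\le\omega_{d-1}\le\frac{(n-d)\omega_d-1}{n-d+1}\quad(1\le d\le n-1).
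\end{equation}
Throughout, an expression containing an infinite exponent is read as a limit. These inequalities imply $\omega_d\ge\frac{d+1}{n-d}$, and they refine Khintchine's transference principle. Laurent asked for the set of all values of $(\omega_0,\dots,\omega_{n-1})$. Roy \cite{Roy} showed that, when $\bu$ ranges over $\R^{n+1}$, every solution of \eqref{SL} occurs. His proof uses parametric geometry of numbers, and it does not place $\bu$ on a given curve.

On the Veronese curve, most of what is known concerns the two extreme exponents taken separately (see the survey \cite{Bu16}). Sprind\v zuk \cite{Sp} proved that $w_n(\xi)=n$ for almost all $\xi$. Bernik \cite{Ber} proved that for all $m\ge1$ and $w\ge m$,
\begin{equation}\label{Bernik}
\dimH\{\xi: w_m(\xi)\ge w\}=\frac{m+1}{w+1},
\end{equation}
where $\dimH$ is the Hausdorff dimension.

For $\lambda_n$, Bugeaud \cite{Bu10} realised all values in $[1,\infty]$ and raised several problems on joint spectra. Problem 1.3 of \cite{BB} asks, among other things, for the dimensions of the two sets $\{\lambda_n\ge\lambda\}$ and $\{\lambda_n=\lambda\}$. Both equal $\frac{2}{n(1+\lambda)}$ for $\lambda>1$ by Schleischitz \cite{Schl}, and for $\lambda\ge\frac{n+4}{3n}$ by Badziahin and Bugeaud \cite{BB}. At the other end, Beresnevich \cite{Be} proved that
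\begin{equation}\label{Beres}
\dimH\{\xi:\lambda_n(\xi)\ge\lambda\}\ge\frac{2-(n-1)\lambda}{1+\lambda}\qquad\text{for }\ \frac1n\le\lambda<\frac3{2n-1}.
\end{equation}
Equality was obtained near $1/n$ by Beresnevich and Yang \cite{BY}, and up to $\frac2{2n-1}$ by Badziahin \cite{Ba}. The remaining ranges are treated in \cite{BDV,VV} for $n=2$, and by Badziahin and Shulga \cite{BS} for $n=3$.

Points of the curve do obey restrictions that general points do not. For example, $\widehat\omega_{n-1}(\xi)\le2n-1$ for transcendental $\xi$ by Davenport and Schmidt \cite{DS}, while this exponent can be infinite for a point with linearly independent coordinates. Does the curve also impose a relation among $\omega_0,\dots,\omega_{n-1}$ beyond \eqref{SL}? This is Laurent's problem for the Veronese curve. To our knowledge it was open for every $n\ge3$, even for the pair $(\lambda_n,w_n)$. The following theorem shows that there is no such relation.

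For $\bo=(\omega_0,\dots,\omega_{n-1})\in[0,\infty]^n$ write
$$E_\bo=\{\xi\in\R:\ \omega_d(\xi)=\omega_d\ \text{ for } 0\le d\le n-1\}.$$

\begin{theorem}\label{joint}
If $\bo$ satisfies \eqref{SL}, then $E_\bo$ contains uncountably many transcendental numbers $\xi$ with $\widehat\omega_d(\xi)=\frac{d+1}{n-d}$ for all $d$. Moreover,
$$\frac{2}{n(1+\omega_{n-1})}\le\dimH E_\bo\le\frac{n+1}{1+\omega_{n-1}}.$$
\end{theorem}

Taking $1/(1+\omega_d)$ to be an affine function of $d$ (see \eqref{SLpsi} below), we find that Khintchine's inequalities are the only ones between $\lambda_n$ and $w_n$.

\begin{corollary}
Let $n\le w\le\infty$. There is a transcendental real number $\xi$ with $w_n(\xi)=w$ and $\lambda_n(\xi)=\lambda$ if and only if
$$\frac{w}{(n-1)w+n}\le\lambda\le\frac{w-n+1}{n}.$$
\end{corollary}

For a single exponent, prescribing the exact value costs no dimension.

\begin{theorem}\label{level}
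Let $0\le d\le n-1$ and $\frac{d+1}{n-d}\le\omega\le\infty$. Then
$$\dimH\{\xi:\omega_d(\xi)=\omega\}=\dimH\{\xi:\omega_d(\xi)\ge\omega\}\ge\frac{d+2}{(n-d)(1+\omega)},$$
and the last inequality is an equality if $\omega>d+1$.
\end{theorem}

In particular, the two dimensions in \cite[Problem 1.3]{BB} coincide for all $n$ and $\lambda\ge1/n$, and \eqref{Beres} holds for the level sets in its whole range. The formula for $\omega>d+1$ interpolates between those of Schleischitz ($d=0$) and Bernik ($d=n-1$). We do not determine the common dimension for all $\omega\le d+1$, nor the exact dimension of $E_\bo$.

The construction follows the insertion method of Kim and Li \cite{KL}, which goes back to Feng and Wu \cite{FW}. They prescribe return times by inserting words, at sparse places, into sequences that have no returns of their own. Each word forces one return and is cut off so that it forces nothing more. We insert words into a generic continued fraction. To control $\omega_d$, the word is an initial segment of the expansion of $2^{1/(d+1)}$. The main task is to show that it affects the other exponents only as much as \eqref{SL} demands. Images of a fixed algebraic number were used as approximants by Schmidt \cite{ST} and Baker \cite{Bak} in their work on $T$-numbers, and continued fractions of algebraic numbers were used by Alnia\c cik \cite{Al} to construct $U_m$-numbers.

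\section{Proof of the main results}

We begin with notation. Put $N=n+1$. Let $\cP$ be the space of real polynomials of degree at most $n$, with its lattice $\cP_\Z$ of integer polynomials. Subspaces of $\cP$ are taken to be rational. Lebesgue measure is written $|\cdot|$. Unless otherwise stated, implied constants depend only on $n$ and on a bound for the real numbers at which polynomials are evaluated.

Given a Euclidean norm on $\cP$, let $L_W$ be the logarithm of the covolume of $W\cap\cP_\Z$ in $W$, with $L_{\{0\}}=0$, and let $S_j=\min_{\dim W=j}L_W$. We use two standard facts. The first is
\begin{equation}\label{submod}
L_{V\cap W}+L_{V+W}\le L_V+L_W .
\end{equation}
The second follows from Minkowski's second theorem: up to $O(1)$, $S_j$ is the sum of the logarithms of the first $j$ successive minima. In particular, $j\mapsto S_j$ is within $O(1)$ of a convex function on $\{0,\dots,N\}$.

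For real $\xi$ and $q$, we write $L_W(\xi,q)$ and $S_j(\xi,q)$ when the norm is
$$\|Q\|_{\xi,q}=\big(\|Q\|^2+e^{2q}Q(\xi)^2\big)^{1/2}.$$
For an interval $I$ put $L_W(I,q)=\sup_{\xi\in I}L_W(\xi,q)$. Let $\bw$ be the exterior product of a basis of $W\cap\cP_\Z$, and let $\iota_\xi$ be contraction with the functional $Q\mapsto Q(\xi)$. Then
\begin{equation}\label{covol}
e^{2L_W(\xi,q)}=\|\bw\|^2+e^{2q}\|\iota_\xi\bw\|^2 .
\end{equation}
So $S_j(\xi,q)$ is nonnegative, and it is nondecreasing and $1$-Lipschitz in $q$. It is also continuous in $(\xi,q)$. For $q\ge0$ we have $q\le S_N(\xi,q)\le q+O(1)$, and hence
\begin{equation}\label{Dir}
S_j(\xi,q)\le jq/N+O(1).
\end{equation}
Comparing the norms at two points gives
\begin{equation}\label{near}
S_j(\xi,q)=S_j(\zeta,q)+O(1)\qquad\text{if }\ |\xi-\zeta|\ll e^{-q}.
\end{equation}
By \cite[Proposition 3.1]{Roy}, for $1\le k\le n$,
\begin{equation}\label{dict}
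\liminf_{q\to\infty}\frac{S_k(\xi,q)}{q}=\frac1{1+\omega_{n-k}(\xi)},\qquad
\limsup_{q\to\infty}\frac{S_k(\xi,q)}{q}=\frac1{1+\widehat\omega_{n-k}(\xi)}.
\end{equation}
In terms of $\psi_k=1/(1+\omega_{n-k})$, the conditions \eqref{SL} become
\begin{equation}\label{SLpsi}
\frac{\psi_1}{1}\le\frac{\psi_2}{2}\le\dots\le\frac{\psi_n}{n}\le\frac1N,\qquad
\frac{1-\psi_1}{N-1}\le\frac{1-\psi_2}{N-2}\le\dots\le\frac{1-\psi_n}{1}.
\end{equation}

We first dispose of the parts of the theorems that follow from \eqref{Bernik}. They rest on a determinant argument in the manner of \cite{DS}. For $d=0$ the next proposition is contained in \cite{Bu10,Schl}.

\begin{proposition}\label{compare}
Let $\xi$ be transcendental and $0\le d\le n-1$. Then
$$\frac{1+w_{d+1}(\xi)}{n-d}\le1+\omega_d(\xi)\le\max\Big\{d+2,\ \frac{1+w_{d+1}(\xi)}{n-d}\Big\}.$$
\end{proposition}

\begin{proof}
Put $m=d+1$ and $k=n-d$. Here constants may also depend on $\xi$ and $w$. Suppose that $D\ne0$ is an integer polynomial of degree at most $m$ with $|D(\xi)|\le\|D\|^{-w}$. The polynomials $D,XD,\dots,X^{k-1}D$ show that $S_k(\xi,q)\le kq/(w+1)+O(1)$ at $q=(w+1)\log\|D\|$. With \eqref{dict}, this gives the first inequality.

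For the second, consider a space $U$ of polynomials with $\dim U=u\ge1$ and $\dim(U+XU)\le u+1$. The successive conditions $XQ\in U,\dots,X^{u-1}Q\in U$ on $Q\in U$ each lower the dimension by at most one. So $U$ is spanned by $Q,XQ,\dots,X^{u-1}Q$ for some $Q$. It follows that if $U$ has no common factor, has maximal degree $n'$, and has positive codimension in $\R[X]_{\le n'}$, then $U+XU$ has smaller codimension in $\R[X]_{\le n'+1}$.

We may assume that $w_m(\xi)$ is finite. Let $w>w_m(\xi)$, and let $Q_1,\dots,Q_k$ realise the first $k$ minima of $\|\cdot\|_{\xi,q}$. Write $Q_i=DR_i$, where $D$ is their greatest common divisor in $\Z[X]$. Then $\deg D\le N-k=m$. With $p=q+\log(|D(\xi)|/\|D\|)$, we have
$$\|Q_i\|_{\xi,q}\asymp\|D\|\,\|R_i\|_{\xi,p},\qquad q-p\le(w+1)\log\|D\|+O(1).$$
Let $n'=\max\deg R_i$. The span of the $R_i$ has codimension at most $m$ in $\R[X]_{\le n'}$. By the previous paragraph, the $X^hR_i$ with $0\le h\le m$ include a basis of $\R[X]_{\le n'+m}$. The integer lattice of this space has covolume at least $e^p$ for $\|\cdot\|_{\xi,p}$, and its nonzero elements have norm at least $1$. Hadamard's inequality therefore gives
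$$p\le(m+1)\sum_{i}\log\|R_i\|_{\xi,p}+O(1).$$
Combining these estimates, we obtain
$$S_k(\xi,q)=k\log\|D\|+\sum_i\log\|R_i\|_{\xi,p}+O(1)\ge\min\Big\{\frac{k}{w+1},\frac1{m+1}\Big\}\,q-O(1).$$
Now apply \eqref{dict} and let $w$ decrease to $w_m(\xi)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{joint} and of the explicit part of Theorem \ref{level}]
Algebraic numbers do not affect the dimensions. The upper bound in Theorem \ref{joint} is \eqref{Bernik} with $m=n$. By Proposition \ref{compare}, the condition $1+w_{d+1}(\xi)\ge(n-d)(1+\omega)$ implies $\omega_d(\xi)\ge\omega$, and the two are equivalent if $\omega>d+1$. Since $(n-d)(1+\omega)\ge N\ge d+2$, formula \eqref{Bernik} applies. It shows that $\dimH\{\omega_d\ge\omega\}\ge\frac{d+2}{(n-d)(1+\omega)}$, with equality if $\omega>d+1$.
\end{proof}

We turn to the constructions. The background for the insertions is the closed set
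$$G(\eps,T)=\{\xi\in[0,3]:\ S_j(\xi,q)\ge(j/N-\eps)q\ \text{ for all } j \text{ and all } q\ge T\}.$$
By Sprind\v zuk's theorem, \eqref{dict} and the bound $S_j\ge jS_1-O(1)$, for each $\eps>0$ almost every $\xi\in[0,3]$ lies in $G(\eps,T)$ for all large $T$.

Let $\cK\subset\{1,\dots,n\}$ be nonempty, and let targets $\psi_k\in[0,k/N]$ be given for $k\in\cK$. For $k\in\cK$, let $A_k(\eps,T)$ be the set of $\xi$ such that
\begin{align*}
S_j(\xi,q)&\ge(\psi_j-3\eps)q\quad\text{for all } j\in\cK\text{ and all } q\ge T,\\
S_k(\xi,q)&<(\psi_k+3\eps)q\quad\text{for some } q\ge T.
\end{align*}
The next lemma reduces both theorems to making one insertion. It plays the role of the Cantor set lemma of \cite{KL}. The way mass is spread over small intervals is familiar from the theory of large intersections \cite{Fa}. Dyadic intervals are half-open.

\begin{lemma}\label{Cantor}
Let $0\le s<1$. Suppose that for each $k\in\cK$ and each small $\eps>0$ there are $T_0$ and $C$ with the following property. If $T\ge T_0$ and $J\subset[0,1)$ is a dyadic interval with $|J\cap G(\eps,T)|\ge|J|/2$, then $J\cap A_k(\eps,T)$ carries an absolutely continuous probability measure $\nu_J$ such that
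\begin{equation}\label{Frost}
\nu_J(I)\le C\,(|I|/|J|)^s\quad\text{for all dyadic } I\subset J.
\end{equation}
Then the set of $\xi$ satisfying
\begin{equation}\label{goal}
\liminf_{q\to\infty}\frac{S_k(\xi,q)}q=\psi_k\quad(k\in\cK),\qquad
\limsup_{q\to\infty}\frac{S_j(\xi,q)}q=\frac jN\quad(1\le j\le n)
\end{equation}
is uncountable and has Hausdorff dimension at least $s$.
\end{lemma}

\begin{proof}
Let $(k_i)$ take each value in $\cK$ infinitely often, and let $(\eps_i)$ be small and decrease to $0$. We construct times $T_i\ge T_0(k_i,\eps_i)$, open sets $U_i$, compact sets $K_i\subset U_i\cap G(\eps_i,T_i)$, and measures $\mu_i$ on $K_i$ with bounded density, such that
$$\mu_i(K_i)>1/2,\qquad \mu_i(I)\le|I|^s\ \text{ for all dyadic } I\subset[0,1).$$
Start with $U_1=(0,1)$, a large $T_1$, and Lebesgue measure on a suitable $K_1$.

Suppose that stage $i$ is complete and that $\mu_i$ has density at most $M$. Let $C=C(k_i,\eps_i)$. Choose a dyadic length $\rho_i$, smaller than the earlier ones, with $M\rho_i\le1/i$ and $CM\rho_i^{1-s}\le1$. Consider the dyadic intervals $J$ of length $\rho_i$ with $|J\cap K_i|\ge\rho_i/2$. If $\rho_i$ is small enough, they lie in $U_i$, and by the Lebesgue density theorem their total $\mu_i$-mass exceeds $1/2$. Put $\mu'=\sum_J\mu_i(J)\nu_J$. For dyadic $I$ we have
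$$\mu'(I)\le\mu_i(I)\ \text{ if }|I|\ge\rho_i,\qquad
\mu'(I)\le CM\rho_i\,(|I|/\rho_i)^s\le|I|^s\ \text{ if }|I|<\rho_i .$$

The measure $\mu'$ is absolutely continuous. So for a large $T_{i+1}\ge T_i+1$ there is a compact set
$$K_{i+1}\subset U_i\cap A_{k_i}(\eps_i,T_i)\cap G(\eps_{i+1},T_{i+1}),\qquad \mu'(K_{i+1})>1/2,$$
on which the density of $\mu'$ is bounded and the second condition defining $A_{k_i}(\eps_i,T_i)$ holds with some $q\le T_{i+1}$. Let $\mu_{i+1}$ be the restriction of $\mu'$ to $K_{i+1}$. By continuity, $K_{i+1}$ has an open neighbourhood $U_{i+1}$, with $\overline{U_{i+1}}\subset U_i$, on which
\begin{align*}
S_j(\xi,q)&\ge(\psi_j-4\eps_i)q&&\text{for all } j\in\cK\text{ and } q\in[T_i,T_{i+1}],\\
S_{k_i}(\xi,q)&\le(\psi_{k_i}+4\eps_i)q&&\text{for some } q\in[T_i,T_{i+1}],\\
S_j(\xi,T_{i+1})&\ge(j/N-2\eps_i)T_{i+1}&&\text{for all } j.
\end{align*}
This completes the induction.

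By these inequalities and \eqref{Dir}, every point of $K=\bigcap_i\overline{U_i}$ satisfies \eqref{goal}. Let $\mu$ be a weak limit point of $(\mu_i)$. It is carried by $K$, it has mass at least $1/2$, and $\mu(I)\ll|I|^s$ for all open intervals $I$. The mass distribution principle gives $\dimH K\ge s$. An open interval of length $\rho_i$ has $\mu$-mass at most $2/i$. Hence $\mu$ has no atoms, and $K$ is uncountable.
\end{proof}

Three more lemmas are needed to produce the measures $\nu_J$. The first is a form of the nondivergence theorem of Kleinbock and Margulis \cite{KM} that controls all the $S_j$ at once. Such a refinement is due to de Saxc\'e \cite{dS}. We derive the version that we need from \cite{KM}.

\begin{lemma}\label{nondiv}
Let $\Phi(x):\cP\to\R^{N+1}$, $x\in\R$, be injective linear maps whose entries are polynomials in $x$ of degree at most $n$. Let $L_W(x)$ and $S_j(x)$ refer to the norm $Q\mapsto\|\Phi(x)Q\|$. Let $I$ be a bounded interval and $F$ a convex function on $\{0,\dots,N\}$ such that $\sup_I L_W\ge F(\dim W)$ for all $W$. Then for $u>0$,
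$$|\{x\in I:\ S_j(x)<F(j)-u\ \text{ for some } j\}|\ll e^{-\kappa u}|I|,$$
where $\kappa>0$ and the implied constant depend only on $n$.
\end{lemma}

\begin{proof}
We have $F(0)\le0$, and raising $F(0)$ preserves convexity. So assume $F(0)=0$. For $W\ne\{0\}$ put $f_W(x)=\exp(L_W(x)-F(\dim W))$. Each $f_W^2$ is a polynomial of bounded degree. By \cite[Proposition 3.2]{KM}, the $f_W$ are therefore $(C,\alpha)$-good on $\R$, with $C$ and $\alpha$ depending only on $n$. Also $\sup_If_W\ge1$, and for each $x$ only finitely many $W$ have $f_W(x)<1$.

Under these hypotheses, \cite[Theorem 4.1]{KM} says the following for $0<\delta<1$. For every $x\in I$ outside a set of measure $O(\delta^\alpha|I|)$, there is a chain of nonzero subspaces such that $\delta\le f_V(x)\le1$ for its members $V$, and $f_U(x)\ge1$ for every other nonzero $U$ comparable with all its members.

Fix such an $x$. Adjoin $\{0\}$ and, if necessary, $\cP$ to get a chain $\{0\}=V_0\subsetneq\dots\subsetneq V_b=\cP$. For any $W$, put $W_i=W\cap V_i$ and $U_i=V_{i-1}+W_i$. Then $V_{i-1}\subset U_i\subset V_i$. By \eqref{submod} and the convexity of $F$,
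\begin{align*}
L_{W_i}(x)-L_{W_{i-1}}(x)&\ge L_{U_i}(x)-L_{V_{i-1}}(x)\\
&\ge F(\dim U_i)-F(\dim V_{i-1})+\log\delta\\
&\ge F(\dim W_i)-F(\dim W_{i-1})+\log\delta .
\end{align*}
Summing over $i$ gives $L_W(x)\ge F(\dim W)+N\log\delta$. Take $\delta=e^{-u/N}$.
\end{proof}

The second lemma describes the inserted word. For $1\le m\le n$ and $r>0$, put
$$k=N-m,\qquad \gamma=2^{1/m},\qquad P(X)=X^m-2,\qquad I_r=[\gamma,\gamma+e^{-r}]\subset[1,3].$$

\begin{lemma}\label{block}
(i) If $y\in I_r$, $q\le r$ and $j\ge k$, then $S_j(y,q)\ge(j-k)q/m-O(1)$.

(ii) For every $\eps>0$, we have $|I_r\setminus G(\eps,Nr/m)|=o(|I_r|)$ as $r\to\infty$.
\end{lemma}

\begin{proof}
If $R\in\cP_\Z$ is not divisible by $P$, then the norm of $R(\gamma)$ is a nonzero integer. Hence
\begin{equation}\label{Liou}
|R(\gamma)|\gg\|R\|^{1-m}.
\end{equation}

(i) We may assume that $q\ge0$ and, by \eqref{near}, that $y=\gamma$. The multiples of $P$ form a subspace of dimension $k$. By \eqref{Liou}, every $R\in\cP_\Z$ outside it has $\|R\|_{\gamma,q}\gg e^{q/m}$. So the first $k$ minima are at least $1$, and the others are $\gg e^{q/m}$.

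(ii) Let $\delta=\eps/3$, and allow constants to depend on $\delta$. Write $N=bm+m'$ with $1\le m'\le m$. Put $m_i=m$ for $0\le i<b$, and $m_b=m'$. The algebraic numbers $1,\gamma,\dots,\gamma^{m'-1}$ are linearly independent over $\mathbb Q$. So Schmidt's theorem \cite{S70} gives
\begin{equation}\label{Schmidt}
|R(\gamma)|\gg\|R\|^{1-m'-\delta}\qquad\text{for all nonzero } R\in\Z[X]\text{ with }\deg R<m'.
\end{equation}
Let $q\ge Nr/m$ and $h=q/N$, so that $r\le mh$. Consider the auxiliary norm
$$\|Q\|_*^2=\|Q\|^2+\sum_{i=0}^be^{2m_ih}\,Q^{(i)}(\gamma)^2,$$
and let $L_W^*$ be the corresponding logarithmic covolume.

Write a nonzero $Q\in\cP_\Z$ as $P^iR$, with $R\in\Z[X]$ not divisible by $P$. Then $i\le b$, and $\deg R<m'$ if $i=b$. Also $\|R\|\ll\|Q\|$ and $|Q^{(i)}(\gamma)|\asymp|R(\gamma)|$. By \eqref{Liou} or \eqref{Schmidt}, we get $\|Q\|_*\gg e^{m_ih}\|Q\|_*^{1-m_i-\delta}$, and so $\|Q\|_*\gg e^{(1-\delta)h}$. Minkowski's theorem then gives
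$$L_W^*\ge(1-\delta)h\dim W-O(1).$$

On the other hand, the Cauchy--Binet formula gives
$$e^{2L_W^*}=\sum_{A\subset\{0,\dots,b\}}\exp\Big(2h\sum_{i\in A}m_i\Big)\,\|\iota_A\bw\|^2,$$
where $\iota_A$ is the successive contraction with the functionals $Q\mapsto Q^{(i)}(\gamma)$, $i\in A$. Suppose that $A$ has least element $i$. Then $\sum_{i'\in A}m_{i'}\le N-im$. Moreover $\iota_{\{i\}}\bw$ is the $i$-th derivative at $\gamma$ of the polynomial map $y\mapsto\iota_y\bw$, which has degree at most $n$. Therefore
$$\|\iota_A\bw\|\ll\|\iota_{\{i\}}\bw\|\ll e^{ir}\sup_{y\in I_r}\|\iota_y\bw\|\le e^{imh}\sup_{y\in I_r}\|\iota_y\bw\|.$$
By \eqref{covol}, this yields $L_W^*\le L_W(I_r,q)+O(1)$. Thus
$$L_W(I_r,q)\ge(1-\delta)\,\frac qN\,\dim W-O(1)\qquad\text{for all } W.$$

Apply Lemma \ref{nondiv} with $u=\delta q$, for each $q\in Nr/m+\Z_{\ge0}$. The exceptional sets have total measure $o(|I_r|)$. Outside them, $S_j(y,q)\ge(j/N-2\delta)q-O(1)$ for these $q$, and hence for all $q\ge Nr/m$. For large $r$, this means that $y\in G(\eps,Nr/m)$.
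\end{proof}

The third lemma puts a generic prefix in front of the inserted word. Let
$$\Gamma_t=\Big\{g=\begin{pmatrix}a&a'\\ c&c'\end{pmatrix}\in{\rm SL}_2(\Z):\ 0<a<c,\ \ 0<c'<c,\ \ \tfrac1{20}e^{t/2}<c\le e^{t/2}\Big\}.$$
For $g\in\Gamma_t$ put $\eta_g=-c'/c$, so that
\begin{equation}\label{gy}
gy=\frac{ay+a'}{cy+c'}=\frac ac-\frac1{c^2(y-\eta_g)} .
\end{equation}
For $y>1$, the continued fraction of $gy$ is one of $a/c$ followed by that of $y$. Each of the fractions $a/c$ and $\eta_g$ determines $g$. Hence the points $a/c$ are $e^{-t}$-separated, and so are the points $\eta_g$.

\begin{lemma}\label{prefix}
Let $\eps>0$, let $\Psi:\{0,\dots,N\}\to[-1,1]$ be convex, and let $y\in[1,3]$ satisfy
\begin{equation}\label{hyp}
\tfrac12j(N-j)t+S_j\big(y,\,q-(N-j)t\big)\ge\Psi(j)\,q\qquad(0\le j\le N,\ q\ge t).
\end{equation}
Then all but $o(e^t)$ elements $g\in\Gamma_t$ satisfy
\begin{equation}\label{concl}
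S_j(gy,q)\ge(\Psi(j)-\eps)\,q\qquad(0\le j\le N,\ q\ge t).
\end{equation}
The bound $o(e^t)$, as $t\to\infty$, is uniform in $y$ and $\Psi$.
\end{lemma}

\begin{proof}
For $g\in\Gamma_t$, the map $Q\mapsto R$ given by $R(Y)=(cY+c')^nQ(gY)$ is an automorphism of $\cP_\Z$. Expanding $Q$ at $a/c$ and using \eqref{gy}, we get
$$R(Y)=\sum_{i=0}^n(-1)^ic^{\,n-2i}\,\frac{Q^{(i)}(a/c)}{i!}\,(Y-\eta_g)^{n-i}.$$
Since $c^2\asymp e^t$ and $1\le y-\eta_g\le4$, it follows that
\begin{equation}\label{transfer}
\|Q\|\asymp\max_{0\le i\le n}e^{(n/2-i)t}|R^{(i)}(\eta_g)|,\qquad |Q(gy)|\asymp e^{-nt/2}|R(y)|.
\end{equation}
Define
$$\Phi_q(\eta)R=\Big(\big(e^{(n/2-i)t}R^{(i)}(\eta)\big)_{0\le i\le n},\ e^{q-nt/2}R(y)\Big).$$
By \eqref{transfer} and Taylor's formula,
\begin{equation}\label{same}
\|Q\|_{gy,q}\asymp\|\Phi_q(\eta)R\|\qquad\text{whenever }\ |\eta-\eta_g|\le e^{-t}.
\end{equation}

The Wronskian of $R_1,\dots,R_j$ depends linearly on $\mathbf v=R_1\wedge\dots\wedge R_j$. Denote it by $\Wr(\mathbf v)$, with $\Wr(\mathbf v)=\mathbf v$ for $j=0$. It is a nonzero polynomial if $\mathbf v\ne0$. The real decomposable unit vectors form a compact set, so
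$$\sup_{\eta\in[-1,0]}|\Wr(\mathbf v)(\eta)|\gg\|\mathbf v\|\qquad\text{for all decomposable }\mathbf v.$$
Let $W$ have dimension $j\ge1$. Both $\bw$ and $\iota_y\bw$ are decomposable. Apply $\Phi_q(\eta)$ to a basis of $W\cap\cP_\Z$. The minor formed from the first $j$ coordinates, and the minor formed from the first $j-1$ coordinates and the last one, are up to sign
$$e^{j(N-j)t/2}\,\Wr(\bw)(\eta)\qquad\text{and}\qquad e^{j(N-j)t/2+q-(N-j)t}\,\Wr(\iota_y\bw)(\eta).$$
By \eqref{covol} and \eqref{hyp}, the supremum over $\eta\in[-1,0]$ of the logarithmic covolume of $W$ for $\Phi_q(\eta)$ is therefore at least
$$\tfrac12j(N-j)t+L_W\big(y,\,q-(N-j)t\big)-O(1)\ge\Psi(j)q-O(1).$$

Apply Lemma \ref{nondiv} with $u=\eps q/2$, for each $q\in t+\Z_{\ge0}$. The union $\mathcal B\subset[-1,0]$ of the exceptional sets has measure $O(\sum_qe^{-\kappa\eps q/2})=o(1)$. The intervals $[\eta_g,\eta_g+e^{-t})$ are disjoint and lie in $[-1,0]$, so at most $e^t|\mathcal B|$ of them are contained in $\mathcal B$. For every other $g$, \eqref{same} gives $S_j(gy,q)\ge(\Psi(j)-\eps/2)q-O(1)$ for $q\in t+\Z_{\ge0}$, and hence for all $q\ge t$. This implies \eqref{concl} when $t$ is large.
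\end{proof}

We can now carry out the insertions.

\begin{proof}[Proof of the remaining part of Theorem \ref{joint}]
Put $\cK=\{1,\dots,n\}$ and $\psi_k=1/(1+\omega_{n-k})$, so that \eqref{SLpsi} holds. Let $s=0$ if $\psi_1=0$, and otherwise let $0<s<2\psi_1/n$ be arbitrary. By \eqref{dict}, it suffices to verify the hypothesis of Lemma \ref{Cantor}.

Fix $k$ and $0<\eps<1/N$. Put $m=N-k$ and $\psi=\max\{\psi_k,\eps\}\le k/N$, and define
$$\Psi(j)=\begin{cases}\dfrac jk\,\psi,&0\le j\le k,\\[2ex] \dfrac{j-k}{m}+\dfrac{N-j}{m}\,\psi,&k\le j\le N.\end{cases}$$
This function is convex, and $\psi_j\le\Psi(j)\le j/N$ for $1\le j\le n$ by \eqref{SLpsi}. Define $\tau$ by $\psi(m+\tau)=km/2$. Then $\tau>0$, since $N\ge3$. If $\psi_1>0$, then $1+\tau\le km/(2\psi)\le n/(2\psi_1)$. So $s(1+\tau)<1$ in all cases.

Let $T$ be large in terms of $n$ and $\eps$, and let $J$ be as in Lemma \ref{Cantor}. Let $t>T$ be large in terms of all these data, and put $r=\tau t$. Thus
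\begin{equation}\label{balance}
\psi\,(mt+r)=kmt/2 .
\end{equation}
The measure $\nu_J$ will be carried by points $gy$ with $g\in\Gamma_t$ and $y\in I_r$.

\smallskip
(i) \emph{The choice of prefixes.} Put $Z=e^{t/2}$. By Dirichlet's theorem, every $\zeta\in J$ satisfies $|\zeta-a/c|\le1/(cZ)$ for some reduced fraction with $1\le c\le Z$. The points for which one can take $c\le Z/20$ have measure at most
$$\sum_{c\le Z/20}(c|J|+3)\frac2{cZ}\le\frac{|J|}{10}+o(1).$$
Remove them from $J\cap G(\eps,T)$, together with the points within $420e^{-t}$ of an endpoint of $J$. A set of measure at least $|J|/3$ remains. Each of its points is within $20e^{-t}$ of the fraction $a/c$ of some $g\in\Gamma_t$. Let $\Gamma_t(J)$ be the set of these $g$. Then
$$\#\Gamma_t(J)\ge|J|e^t/120 .$$
Let $g\in\Gamma_t(J)$ and $y\in[1,3]$. By \eqref{gy}, $|gy-a/c|\le400e^{-t}$. So $gy$ lies in $J$, within $420e^{-t}$ of $G(\eps,T)$. By \eqref{near}, for $1\le j\le n$,
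\begin{equation}\label{early}
S_j(gy,q)\ge(j/N-\eps)q-O(1)\ge(\psi_j-3\eps)q\qquad(T\le q\le t).
\end{equation}

(ii) \emph{The forced approximation.} Let $g\in\Gamma_t(J)$ and $y\in I_r$. Define the integer polynomial $D$, of degree at most $m$, by $(cY+c')^mD(gY)=P(Y)$. By \eqref{transfer} in degree $m$,
$$\|D\|\ll e^{mt/2},\qquad |D(gy)|\ll e^{-mt/2-r}.$$
At $q=mt+r$, the polynomials $D,XD,\dots,X^{k-1}D$ therefore have norm $O(e^{mt/2})$. By \eqref{balance}, for this $q$,
\begin{equation}\label{dip}
S_k(gy,q)\le\psi q+O(1)<(\psi_k+3\eps)q .
\end{equation}

(iii) \emph{The absence of better approximations.} Put
$$\eps'=\frac{\eps}{1+N\tau},\qquad \mathcal Y=I_r\cap G(\eps',Nr/m).$$
By Lemma \ref{block}(ii), $|\mathcal Y|\ge e^{-r}/2$. We claim that every $y\in\mathcal Y$ satisfies \eqref{hyp} with $\Psi-2\eps$ in place of $\Psi$.

This is clear for $j=0$ and $j=N$. Let $1\le j\le n$ and $q\ge t$. Put $l=N-j$, $p=q-lt$ and $p^+=\max\{p,Nr/m\}$. Then $\eps'p^+\le\eps q$, and the Lipschitz property gives
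$$S_j(y,p)\ge S_j(y,p^+)-(p^+-p)\ge\min\Big\{p-\frac{lr}m,\ \frac{jp}N\Big\}-\eps q .$$
Let $p_0=lr/m$ if $j\le k$, and $p_0=r$ if $j>k$. Define the continuous function
$$f(x)=\begin{cases}\max\{0,j-k\}\,x/m,&x\le p_0,\\ \min\{x-lr/m,\ jx/N\},&x\ge p_0.\end{cases}$$
For $p\ge p_0$ we use the preceding estimate. For $p\le p_0$ we use $S_j\ge0$ if $j\le k$, and Lemma \ref{block}(i) if $j>k$. In all cases,
$$S_j(y,p)\ge f(p)-\eps q-O(1)\ge f(p)-2\eps q .$$
The slope of $f$ is at most $\Psi(j)$ to the left of $p_0$, and at least $j/N\ge\Psi(j)$ to the right. So $f(x)-\Psi(j)x$ is smallest at $p_0$, and the claim reduces to
$$\Psi(j)(p_0+lt)\le f(p_0)+\frac{jlt}2 .$$
If $j\le k$, then $f(p_0)=0$, and by \eqref{balance} the left side is $\frac{jl}{km}\psi(r+mt)=\frac{jlt}2$. If $j>k$, then $1\le l<m$, so $m\ge2$. By \eqref{balance}, the left side is then
$$\frac{(j-k)r}m+\frac{(j-k)lt}m+\frac lm\,\psi\,(r+lt)\le f(p_0)+\frac{(j-k)lt}2+\frac{klt}2 .$$
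This proves the claim.

By Lemma \ref{prefix}, for each $y\in\mathcal Y$, at least half of the $g\in\Gamma_t(J)$ satisfy
\begin{equation}\label{late}
S_j(gy,q)\ge(\Psi(j)-3\eps)q\ge(\psi_j-3\eps)q\qquad(1\le j\le n,\ q\ge t).
\end{equation}

(iv) \emph{The measure.} Equip $\Gamma_t(J)\times\mathcal Y$ with the product of counting measure and Lebesgue measure. The pairs satisfying \eqref{late} form a closed set $\Omega$ of mass $\gg|J|e^{t-r}$. Restrict the measure to $\Omega$, normalise it, and let $\nu_J$ be its image under $(g,y)\mapsto gy$. Then $\nu_J$ is absolutely continuous. By \eqref{early}, \eqref{dip} and \eqref{late}, it is carried by $J\cap A_k(\eps,T)$.

An interval $I\subset J$ meets $O(1+|I|e^t)$ of the sets $gI_r$, and each map $y\mapsto gy$ has derivative $\asymp e^{-t}$ on $I_r$. Hence
$$\nu_J(I)\ll\frac{1+|I|e^t}{|J|e^t}\,\min\{1,|I|e^{t+r}\}.$$
If $|I|\ge e^{-t}$, this is $\ll|I|/|J|$. If $|I|<e^{-t}$, it is
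$$\ll|J|^{-1}e^{-t(1-s(1+\tau))}|I|^s\le|I|^s$$
for large $t$. So \eqref{Frost} holds with a constant that does not depend on $J$ or $T$, and Lemma \ref{Cantor} applies.
\end{proof}

For Theorem \ref{level}, the inserted words are binary. They are initial segments of numbers whose exponent is too large, and each is cut off as soon as it forces the desired value. Exact approximation in $\R^n$ was studied through lattice trajectories by Bandi and de Saxc\'e \cite{BdS}.

\begin{proof}[Proof of the remaining part of Theorem \ref{level}]
Put $k=n-d$, $\cK=\{k\}$ and $\psi_k=\psi=1/(1+\omega)$. If $\psi=0$, the two sets are equal. If $\psi=k/N$, both have full measure. So assume $0<\psi<k/N$, and let $E=\{\xi:\omega_d(\xi)>\omega\}$. It suffices to verify the hypothesis of Lemma \ref{Cantor} for every $s$ with $0<s<\dimH E$.

An invertible rational affine map of $\xi$ acts on $\bu$ by an element of ${\rm GL}_N(\mathbb Q)$. It therefore preserves the Borel set $E$. By Frostman's lemma, $E\cap[0,1)$ carries a probability measure $\sigma$ with $\sigma(I)\le C_0|I|^s$ for all intervals $I$. Let $\eps<(k/N-\psi)/2$, let $T$ be large in terms of $n$ and $\eps$, and let $J$ be as in Lemma \ref{Cantor}. Let $\sigma_J$ be the image of $\sigma$ under the increasing affine map of $[0,1)$ onto $J$. It is carried by $E\cap J$, and $\sigma_J(I)\le C_0(|I|/|J|)^s$.

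\smallskip
(i) \emph{The cutting rule.} For a dyadic interval $I\subset J$, let $F_{I,q}$ be the greatest convex function on $\{0,\dots,N\}$ such that $F_{I,q}(\dim W)\le L_W(I,q)$ for all $W$. Put
$$\Delta(I)=\inf_{q\ge T}\frac{F_{I,q}(k)}q .$$
Since $j\mapsto S_j(\xi,q)$ is within $O(1)$ of a convex function,
\begin{equation}\label{forced}
S_k(\xi,q)\le F_{I,q}(k)+O(1)\qquad\text{for all }\xi\in I.
\end{equation}
As $J$ meets $G(\eps,T)$, this gives $\Delta(J)\ge k/N-2\eps>\psi$. On the other hand, if $\xi\in E\cap J$, then $L_W(\xi,q)<\psi q$ for some $q\ge T$ and some $W$ of dimension $k$. By continuity, $\Delta(I)<\psi$ for all small dyadic $I$ containing $\xi$.

Let $\mathcal I$ be the family of maximal dyadic intervals $I\subset J$ with $\Delta(I)<\psi$. Its members are disjoint proper subintervals of $J$, and they cover $E\cap J$. By \eqref{covol}, $e^{2L_W(\xi,q)}$ is a polynomial in $\xi$ of bounded degree. So passing from $I$ to its dyadic parent increases $L_W(I,q)$ by at most $O(1)$, and increases $\Delta(I)$ by at most $O(1/T)$. Hence
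$$\psi-\eps\le\Delta(I)<\psi\qquad(I\in\mathcal I).$$

(ii) \emph{The continuation.} Let $I\in\mathcal I$. By \eqref{forced}, there is $q\ge T$ such that $S_k(\xi,q)<(\psi+\eps)q$ throughout $I$. Now apply Lemma \ref{nondiv} with $F=F_{I,q}$ and $u=\eps q$, for each $q\in T+\Z_{\ge0}$. As $T$ is large, the exceptional sets have total measure at most $|I|/2$. Outside them, $S_k(\xi,q)\ge(\psi-2\eps)q-O(1)$ for all $q\ge T$. Thus
$$|I\cap A_k(\eps,T)|\ge|I|/2 .$$

(iii) \emph{The measure.} Define $\nu_J$ by spreading the mass $\sigma_J(I)$ uniformly over $I\cap A_k(\eps,T)$, for each $I\in\mathcal I$. This is an absolutely continuous probability measure. Let $I'\subset J$ be dyadic. If $I'\subset I$ for some $I\in\mathcal I$, then
$$\nu_J(I')\le2\sigma_J(I)\,\frac{|I'|}{|I|}\le2C_0\Big(\frac{|I'|}{|J|}\Big)^s .$$
Otherwise, every member of $\mathcal I$ that meets $I'$ is contained in it, and $\nu_J(I')=\sigma_J(I')$. So \eqref{Frost} holds with $C=2C_0$.

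Lemma \ref{Cantor} and \eqref{dict} now give $\dimH\{\omega_d=\omega\}\ge\dimH E$. Since $\{\omega_d\ge\omega\}$ is the union of $\{\omega_d=\omega\}$ and $E$, the theorem follows.
\end{proof}

\end{document}
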